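\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Colorful Carath\'eodory and Tverberg Partitions\\ via Radial Isotropic Position}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\normalsize
Given $d+1$ sets in $\R^d$ whose convex hulls contain the origin, one can choose a point from each so that the origin is still in the convex hull. Mulzer and Stein asked whether such a choice can be found in polynomial time if we are given polynomially many sets instead. We show that it can, deterministically, and that $O(d\log d)$ sets suffice. We also give a deterministic polynomial time algorithm that partitions $n=\Omega(d^3)$ points into $\Omega(n/d)$ parts whose convex hulls have a common point. This is within a constant factor of Tverberg's theorem, and improves on the bound $\Omega(n/(d^2\log d))$. Both algorithms are based on radial isotropic position.
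\end{abstract}

\section{Introduction}

The colorful Carath\'eodory theorem and Tverberg's theorem are two basic existence results in convex geometry that have long resisted efficient algorithms \cite{BO, MMSS}. We start with the objects they produce:

\begin{definition}
A {\em color class} is a finite set $P\subset\R^d$ with $0\in\conv(P)$. Given color classes $P_1,\dots,P_N$, a {\em colorful choice} is a sequence of points $p_j\in P_j$ with $0\in\conv\{p_1,\dots,p_N\}$. A {\em Tverberg partition} of a list of points in $\R^d$ is a partition into parts whose convex hulls have a point in common.
\end{definition}

B\'ar\'any \cite{Bar} proved that a colorful choice exists whenever $N\ge d+1$. The problem of finding one was introduced by B\'ar\'any and Onn \cite{BO}, whose algorithm is efficient when every class, normalized to the unit sphere, contains a large ball around the origin in its convex hull. In general the problem lies in $\mathsf{PPAD}\cap\mathsf{PLS}$ \cite{MMSS}. Extra classes can only help, and Mulzer and Stein \cite{MS} showed that with $\Theta(d^2\log d)$ of them a colorful choice can be found in time $d^{O(\log d)}$. They left open the following:

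\begin{question}\label{q:color}
Can a colorful choice be found in polynomial time when the number of color classes is a sufficiently large polynomial in $d$?
\end{question}

Tverberg \cite{Tv} proved that any $n$ points have a Tverberg partition with $\lceil n/(d+1)\rceil$ parts. Miller and Sheehy \cite{MiS} found $n/(2(d+1)^2)$ parts in time $n^{O(\log d)}$, and Mulzer and Werner \cite{MW} found $n/(4(d+1)^3)$ parts in time $d^{O(\log d)}n$. The best guarantee we are aware of in time polynomial in both $n$ and $d$ is $\Omega(n/(d^2\log d))$ parts, by a randomized algorithm of Har-Peled and Zhou \cite{HZ}. All of these lose at least a factor of $d$, however large $n$ is.

\begin{question}\label{q:tv}
Can a Tverberg partition with $\Omega(n/d)$ parts be found in polynomial time?
\end{question}

We answer Question~\ref{q:color} affirmatively, and we do the same for Question~\ref{q:tv} as soon as $n=\Omega(d^3)$. Throughout, inputs are rational and running times are measured in terms of their bit length.

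\begin{theorem}[Main]\label{thm:color}
There is an absolute constant $C$ and a deterministic polynomial time algorithm that finds a colorful choice for any $N\ge Cd\log(2d)$ color classes in $\Q^d$.
\end{theorem}

\begin{theorem}\label{thm:tv}
There are absolute constants $c,C'>0$ and a deterministic polynomial time algorithm that, given $n$ points in $\Q^d$, finds a Tverberg partition with at least $cn/d$ parts if $n\ge C'd^3$, and with at least $cn/(d\log (2d))$ parts for every $n$.
\end{theorem}

Theorem~\ref{thm:color} also says something about exactly $d+1$ classes. By repeating each class, we can find a set with $O(\log (2d))$ points from each class that has the origin in its convex hull. Mulzer and Stein \cite{MS} achieved this in polynomial time with $\lceil\epsilon d\rceil$ points per class, for any fixed $\epsilon>0$.

As for optimality, a colorful choice need not exist with fewer than $d+1$ classes, and generic points have no Tverberg partition with more than $\lceil n/(d+1)\rceil$ parts. So the bound $cn/d$ is tight up to the constant, and the other two bounds are tight up to a logarithm. We do not know how to remove these logarithms, and we do not resolve the exact problem with $N=d+1$.

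Our approach is taken from Hamilton and Moitra's solution of the Paulsen problem \cite{HaM}. They perturb a set of vectors into general position, and then apply a linear map and rescale the vectors so that they become unit vectors with a scalar second moment matrix. This is called {\em radial isotropic position}. The perturbation can be arbitrarily small, and the map can be arbitrarily ill-conditioned. That suits our problems well, because having the origin in the convex hull is unaffected by invertible linear maps and by rescaling individual vectors.

Informally, here is why this position helps. Take a linear dependency with positive coefficients inside a color class, and normalize its terms to be unit vectors. It turns into a probability distribution on the class with mean zero. We find one linear map that makes all of these distributions isotropic on average. Now draw a vector from each class. The sum of the draws is not zero, but it has a small inner product with each of them, and so it can be cancelled by changing every coefficient a little. The coefficients stay positive, and we get a colorful choice.

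The logarithm comes from the random draws, and avoiding it in Theorem~\ref{thm:tv} takes another argument. We show that for vectors in this position with mean zero, and for {\em any} ordering of them, there is a simplex containing the origin that uses only an $O(d/n)$ fraction of every prefix. As in \cite{HaM}, inequalities between prefix sums then turn into a bound on a linear cost. This lets us remove one simplex after another while keeping the remaining vectors in position.

\subsection*{Connections to Centerpoints, Sampling and Discrepancy}

The closest earlier work is that of Cherapanamjeri \cite{Ch}, who used radial isotropic position to give a randomized polynomial time algorithm for finding a point of Tukey depth $\Omega(n/d)$. The idea that this position exposes a deep point is his. Depth alone does not give our bounds: cutting a point set randomly into $\epsilon$-nets around a deep point, as in \cite{HZ}, needs parts of size $d^2\log d$. In the other direction, the common point of a Tverberg partition with $r$ parts has depth at least $r$. So for $n\ge C'd^3$, Theorem~\ref{thm:tv} deterministically finds a point of depth $\Omega(n/d)$ along with a certificate of its depth.

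Radial isotropic position goes back to Barthe \cite{B} and Forster \cite{F}. Our version for color classes resembles the $\ell_1$ Lewis weights, which are used to sample $O(d\log d)$ rows of a matrix while preserving $\ell_1$ norms \cite{Ta, CP}. We derandomize our sampling with Tropp's proof of the matrix Bernstein inequality \cite{Tr}, in the manner of Wigderson and Xiao \cite{WX}. Finally, the simplex that is sparse in every prefix is found by a walk that freezes one coordinate at a time, as in Beck and Fiala \cite{BF}. Walks guided by the curvature of a potential appear in \cite{PV}, and were used for sparsification under linear constraints in \cite{LWZ}.

\section{Radial Isotropic Position and the Proof}

We need a version of radial isotropic position in which each set of vectors, rather than each vector, carries one unit of mass.

\begin{definition}
Let $X_1,\dots,X_N$ be finite lists of nonzero vectors in $\R^d$. For $x\in X_j$, let $p(x)=\|x\|/\sum_{x'\in X_j}\|x'\|$. The lists are in {\em radial isotropic position} if
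$$\sum_{j=1}^N\sum_{x\in X_j}p(x)\,\frac{xx^T}{\|x\|^2}=\frac Nd\,I.$$
\end{definition}

When every list has one element, this is the usual notion. The weights are chosen so that if the vectors of $X_j$ sum to zero, then the unit vectors $x/\|x\|$ have mean zero under $p$. We only need to reach this position approximately. The following statement, proved in Section~\ref{sec:alg}, does so without reference to coordinates.

\begin{theorem}\label{thm:scale}
Let $X_1,\dots,X_N$ be finite lists of nonzero vectors in $\Z^d$, with $N\ge d$. Suppose that from any $d$ of the lists we can pick one vector each to form a basis. Then in deterministic polynomial time we can find rational numbers $t(x)>0$ with the following property. Set $u(x)=x/t(x)$, and for $x\in X_j$ set $p(x)=t(x)/\sum_{x'\in X_j}t(x')$. Then
$$M=\sum_{j=1}^N\sum_{x\in X_j}p(x)\,u(x)u(x)^T$$
is invertible, and $u(x)^TM^{-1}u(x)\le 5d/N$ for every $x$.
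\end{theorem}

Two remarks: $(1)$ After multiplying every vector by $M^{-1/2}$, the conclusion reads $M=I$ and $\|u(x)\|^2\le 5d/N$. We use these coordinates in the analysis. $(2)$ The algorithms never have to take this square root. The scalars they use are built from the rational numbers $u(x)^TM^{-1}u(x')$, and the matrices they use become rational after conjugation by $M^{1/2}$.

Let $f_1,\dots,f_d$ be the standard basis and let $f_0=-(f_1+\dots+f_d)$.

\begin{proof}[Proof of Theorem~\ref{thm:color}]
We may assume $N=\lceil Cd\log(2d)\rceil$, since points from any further classes can be chosen arbitrarily. We may also assume that no class contains the point $0$. By linear programming, in each class we can find integer vectors $x_1,\dots,x_k$ with $k\le d+1$ that are positive multiples of points of the class and sum to zero. Let $H$ bound the absolute values of their entries over all classes.

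First we perturb. Let $K=2d\cdot d!\,H^d$, and replace the class by the list $X_j$ consisting of
$$Kx_1+f_0,\ \dots,\ Kx_1+f_d,\quad (d+1)Kx_2,\ \dots,\ (d+1)Kx_k.$$
These are at most $2d+1$ nonzero vectors, and they sum to zero. They span $\R^d$ because the differences $f_a-f_0$ do. Each one is a positive multiple of a vector within $\ell_\infty$ distance $1/K$ of some $x_i$. By Claim~\ref{claim:gap} below, a colorful choice for $X_1,\dots,X_N$ therefore gives one for the original classes.

Since each $X_j$ spans $\R^d$, Theorem~\ref{thm:scale} applies. Let $U_j$ be the random vector that equals $u(x)$ with probability $p(x)$, for $x\in X_j$. Its mean is a multiple of $\sum_{x\in X_j}x=0$. In the coordinates where $M=I$, and with $\epsilon=5d/N$, we have
\begin{equation}\label{eq:iso}
\E\,U_j=0,\qquad \sum_{j=1}^N\E\,U_jU_j^T=I,\qquad \|U_j\|^2\le\epsilon\ \text{ always.}
\end{equation}
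Let $D=d+(2d+1)N$. If $C$ is large enough then $36\epsilon\le 1/(576\ln(4D))$. In Lemma~\ref{lem:select} we show that under these conditions we can find a value $u_j$ of each $U_j$, and weights $w_j>0$, with $\sum_jw_ju_j=0$. Each $u_j$ is a positive multiple of a vector in $X_j$, so this is a colorful choice.
\end{proof}

\begin{lemma}\label{lem:select}
Suppose that $U_1,\dots,U_N$ take at most $2d+1$ values each and satisfy \eqref{eq:iso}, and that $36\epsilon\le1/(576\ln(4D))$ where $D=d+(2d+1)N$. Then in deterministic polynomial time we can find a value $u_j$ of each $U_j$ and weights $w_j\in[1/2,3/2]$ with $\sum_jw_ju_j=0$.
\end{lemma}

\begin{proof}
Take the $U_j$ to be independent, and let $M_j=\E\,U_jU_j^T$. We apply Lemma~\ref{lem:bern} below three times with $\rho=36\epsilon$. Each time, the matrices have dimension at most $D$.

First we split the classes in two. Let $Y_j=\pm M_j$ with a uniformly random sign. We have $\|M_j\|\le\epsilon$, and so $\sum_jM_j^2\preceq\epsilon I$. We obtain a partition $[N]=A\cup B$ for which $M_A=\sum_{j\in A}M_j$ and $M_B=\sum_{j\in B}M_j$ satisfy $\|M_A-M_B\|\le1/12$. Since $M_A+M_B=I$, both are at least $I/3$.

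Second we choose the vectors for $A$. Let $\mathcal V$ be the set of all possible values of the $U_j$ with $j\in B$. For $j\in A$, let
$$Y_j=\big(U_jU_j^T-M_j\big)\oplus\diag\big(\ip{U_j}{M_B^{-1}v}\big)_{v\in\mathcal V}.$$
This has mean zero and norm at most $3\epsilon$. The first block of $\sum_{j\in A}\E\,Y_j^2$ is at most $\epsilon M_A\preceq\epsilon I$, and its diagonal entry indexed by $v$ is at most $\|M_B^{-1}v\|^2\le9\epsilon$. We obtain values $u_j$ for $j\in A$ such that $\widehat M=\sum_{j\in A}u_ju_j^T$ and $s=\sum_{j\in A}u_j$ satisfy
$$\widehat M\succeq I/4\qquad\text{and}\qquad|\ip{s}{M_B^{-1}v}|\le1/12\ \text{ for all }v\in\mathcal V.$$

Third we choose the vectors for $B$, with weights that cancel $s$ on average. For $v\in\mathcal V$ let $\omega(v)=1-\ip{s}{M_B^{-1}v}$, which lies in $[1/2,3/2]$. For $j\in B$ let $Z_j=\omega(U_j)U_j$. Since $\E\,U_j=0$,
$$\sum_{j\in B}\E\,Z_j=-M_BM_B^{-1}s=-s.$$
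Now let
$$Y_j=\diag\big(\ip{Z_j-\E\,Z_j}{\widehat M^{-1}u_k}\big)_{k\in A}.$$
This has mean zero and norm at most $12\epsilon$. The $k$th entry of $\sum_{j\in B}\E\,Y_j^2$ is at most $\frac94\|\widehat M^{-1}u_k\|^2\le36\epsilon$. We obtain values $u_j$ for $j\in B$ such that the error
$$e=s+\sum_{j\in B}\omega(u_j)u_j$$
satisfies $|\ip{e}{\widehat M^{-1}u_k}|\le1/12$ for all $k\in A$.

Finally we let the vectors in $A$ absorb the error. Set $w_j=\omega(u_j)$ for $j\in B$, and $w_k=1-\ip{e}{\widehat M^{-1}u_k}$ for $k\in A$. All the weights lie in $[1/2,3/2]$, and
$$\sum_{k\in A}w_ku_k+\sum_{j\in B}w_ju_j=(s-e)+(e-s)=0.\qedhere$$
\end{proof}

The next lemma is a standard derandomization \cite{Tr, WX}. We include a proof to fix the constants.

\begin{lemma}\label{lem:bern}
Let $Y_1,\dots,Y_N$ be independent random symmetric matrices of dimension at most $D$, with explicitly given finite distributions. Suppose that $\E\,Y_j=0$, that $\|Y_j\|\le\rho$ always, and that $\sum_j\E\,Y_j^2\preceq\rho I$, where $\rho\le1/(576\ln(4D))$. Then we can find a value $y_j$ of each $Y_j$ with $\|\sum_jy_j\|\le1/12$, deterministically and in time polynomial in the input size and $1/\rho$.
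\end{lemma}

\begin{proof}
Replace $Y_j$ by $Y_j\oplus(-Y_j)$, so that it suffices to bound the largest eigenvalue. Let $\beta=1/(24\rho)$. Having chosen $y_1,\dots,y_t$, define
$$\Phi_t=\Tr\exp\Big(\beta\sum_{j\le t}y_j+\beta^2\sum_{j>t}\E\,Y_j^2\Big).$$
Since $\|\beta Y_j\|\le1$, we have $\E\,e^{\beta Y_j}\preceq I+\beta^2\E\,Y_j^2$, and hence $\log\E\,e^{\beta Y_j}\preceq\beta^2\E\,Y_j^2$. Lieb's theorem \cite{L} says that for symmetric $G$, the map $W\mapsto\Tr\exp(G+\log W)$ is concave on positive definite matrices. By Jensen's inequality,
$$\E\,\Tr\exp(G+\beta Y_j)\le\Tr\exp(G+\beta^2\E\,Y_j^2).$$
So some value of $Y_{t+1}$ gives $\Phi_{t+1}\le\Phi_t$. The exponents have polynomially bounded norm, so we can use the Taylor series to evaluate every candidate within a factor $1+1/(10N)$, and take the best. This gives $\Phi_N\le2\Phi_0\le4De^{\beta^2\rho}$. The largest eigenvalue of $\sum_jy_j$ is then at most $\beta\rho+\ln(4D)/\beta\le1/12$.
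\end{proof}

\begin{claim}\label{claim:gap}
Let $x_1,\dots,x_k\in\Z^d$ have entries of absolute value at most $H\ge1$, and suppose $\|x_i'-x_i\|_\infty<1/(d\cdot d!\,H^d)$ for all $i$. If $0\in\conv\{x_i'\}$ then $0\in\conv\{x_i\}$.
\end{claim}

\begin{proof}
Suppose $0\notin\conv\{x_i\}$. Then the system $\ip{\theta}{x_i}\ge1$ is feasible. It has a solution obtained by solving a nonsingular square subsystem with equality and setting the other coordinates to zero. By Cramer's rule this solution has $\|\theta\|_\infty\le d!\,H^d$. Hence $\ip{\theta}{x_i'}>0$ for all $i$, and $0\notin\conv\{x_i'\}$.
\end{proof}

\section{Tverberg Partitions}

We will use Sarkaria's reformulation of Tverberg's theorem \cite{S}. Let the points be $p_1,\dots,p_n$, and let $v_i=(p_i,1)\in\R^{d+1}$. Fix $r\ge2$. In this section $f_0,\dots,f_{r-1}$ denote the vectors defined above, taken in $\R^{r-1}$. A labeling $a:[n]\to\{0,\dots,r-1\}$ is a Tverberg partition with $r$ parts if and only if
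\begin{equation}\label{eq:sark}
0\in\conv\{v_i\otimes f_{a(i)}:i\in[n]\}.
\end{equation}
Indeed, the only linear dependency among the $f_a$ is that they sum to zero. So $\sum_iw_i\,v_i\otimes f_{a(i)}=0$ holds exactly when the $r$ sums $\sum_{i:a(i)=a}w_iv_i$ are equal. Their last coordinates are the total weights of the parts.

\begin{proof}[Proof of Theorem~\ref{thm:tv}]
We fix $C'$ large and then $c$ small. First suppose $n<C'd^3$. Let $r=\lceil cn/(d\log(2d))\rceil$, and assume $r\ge2$ since otherwise there is nothing to do. The $n$ sets $\{v_i\otimes f_a:0\le a<r\}$ are color classes in dimension $d'=(d+1)(r-1)\le2cn/\log(2d)$. We have $\log(2d')=O(\log(2d))$, so $n\ge Cd'\log(2d')$ when $c$ is small. Theorem~\ref{thm:color} finds a labeling that satisfies \eqref{eq:sark}.

Now suppose $n\ge C'd^3$. Scale the points so that they are integral, and perturb $p_i$ to $p_i+\eta\,(i,i^2,\dots,i^d)$. The determinant of any $d+1$ of the perturbed vectors $v_i$ is a polynomial in $\eta$. Its coefficients are integers of polynomial bit length, and its leading coefficient is a nonzero Vandermonde determinant. So we can choose $\eta>0$ of polynomial bit length such that every $d+1$ of these vectors form a basis. By Claim~\ref{claim:gap} applied to \eqref{eq:sark}, in dimension at most $(d+1)n$, we can also make $\eta$ so small that every Tverberg partition of the perturbed points is one of the original points. From now on we work with the perturbed points.

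Clear denominators, and apply Theorem~\ref{thm:scale} in dimension $d+1$ with each vector as its own list. After the change of coordinates we have vectors $\tilde u_i$, where $\tilde u_i$ is the image of a positive multiple of $v_i$, with
$$\sum_i\tilde u_i\tilde u_i^T=I\qquad\text{and}\qquad\|\tilde u_i\|^2\le\epsilon=5(d+1)/n.$$
There is a linear functional that is positive on every $\tilde u_i$, namely the original last coordinate. It is also positive on $b=\sum_i\tilde u_i$. Let $u_i$ be the orthogonal projection of $\tilde u_i$ onto $b^\perp$, which we identify with $\R^d$. Then
\begin{equation}\label{eq:centered}
\sum_{i=1}^nu_i=0,\qquad\sum_{i=1}^nu_iu_i^T=I,\qquad\|u_i\|^2\le\epsilon\ \text{ for all }i.
\end{equation}
If $C'$ is large enough then $n^2\epsilon^3\le10^{-4}$. Lemma~\ref{lem:pack} now finds $\lfloor n/(8800(d+1))\rfloor$ disjoint sets $G\subseteq[n]$ with $0\in\conv\{u_i:i\in G\}$.

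For each such $G$, some convex combination of $\{\tilde u_i:i\in G\}$ is a multiple of $b$. Applying the functional shows that the multiple is positive. Return to the original coordinates and divide by the last coordinate. We see that the point represented by $b$ lies in $\conv\{p_i:i\in G\}$ for every $G$. Adding the unused points to any one part completes the partition.
\end{proof}

Taking traces in \eqref{eq:centered} gives $d\le\epsilon n$, which we will use freely.

\begin{lemma}\label{lem:pack}
Suppose that $u_1,\dots,u_n\in\R^d$ satisfy \eqref{eq:centered} and that $n^2\epsilon^3\le10^{-4}$. Then in deterministic polynomial time we can find $\lfloor1/(1760\epsilon)\rfloor$ disjoint sets $G\subseteq[n]$ with $0\in\conv\{u_i:i\in G\}$.
\end{lemma}

\begin{proof}
We find the sets one at a time. Let $R$ be the set of indices removed so far, and let $P=[n]\setminus R$. To measure how far the remaining vectors are from satisfying \eqref{eq:centered}, define
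$$\psi_i=\big(\sqrt\epsilon\,u_i,\ u_iu_i^T-I/n\big)\qquad\text{and}\qquad\Psi=\sum_{i\in R}\psi_i,$$
where the matrix part carries the Frobenius inner product. We have $\sum_{i=1}^n\psi_i=0$ and $\|\psi_i\|^2\le\epsilon^2+(\epsilon+\sqrt d/n)^2\le5\epsilon^2$. Let $h=220\epsilon n$. We will maintain that after $t$ steps
$$|R|\le th\qquad\text{and}\qquad\|\Psi\|^2\le5th^2\epsilon^2.$$
As long as $t\le1/(1760\epsilon)=n/(8h)$, this gives $|R|\le n/8$ and $\|\Psi\|^2\le137.5\,n^2\epsilon^3\le1/64$.

We begin a step by putting the remaining vectors back in position. The bounds on $|R|$ and $\|\Psi\|$ imply that $M_P=\sum_{i\in P}u_iu_i^T\succeq\frac34I$, and that $s=\sum_{i\in R}u_i$ satisfies $\sqrt\epsilon\,\|s\|\le1/8$. For $i\in P$ let
$$z_i=\big(1+\ip{M_P^{-1}s}{u_i}\big)u_i.$$
The scalar factor lies in $[5/6,7/6]$, and $\sum_{i\in P}z_i=-s+s=0$. Moreover
$$z_i^T\Big(\sum_{k\in P}z_kz_k^T\Big)^{-1}z_i\le\frac{49}{25}\cdot\frac43\,\epsilon\le3\epsilon.$$
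So after a change of coordinates, the $z_i$ satisfy \eqref{eq:centered} with $3\epsilon$ in place of $\epsilon$.

Let $a_i=\ip{\Psi}{\psi_i}$, with positive and negative parts $a_i^+$ and $a_i^-$. Relabel $P$ as $1,\dots,|P|$ so that $a_i^+$ is non-increasing, and set $a^+_{|P|+1}=0$. Apply Lemma~\ref{lem:prefix} to the $z_i$ in this order. We get a set $G\subseteq P$ of size at most $d+1$ with $0\in\conv\{u_i:i\in G\}$, and with $|G\cap[m]|\le216\epsilon m$ for all $m$. Summing by parts,
$$\sum_{i\in G}a_i^+=\sum_{m=1}^{|P|}(a_m^+-a_{m+1}^+)\,|G\cap[m]|\le216\epsilon\sum_{m=1}^{|P|}(a_m^+-a_{m+1}^+)\,m=216\epsilon\sum_{i\in P}a_i^+.$$

We offset this cost by discarding a few more vectors. Since $\sum_{i\in P}a_i=-\|\Psi\|^2\le0$, we have $\sum_{i\in P}a_i^+\le\sum_{i\in P}a_i^-$. Take the $\lceil216\epsilon n\rceil$ indices of $P$ with the largest values of $a_i^-$, and let $G'$ consist of those among them with $a_i<0$. Then $\sum_{i\in G'}a_i\le-216\epsilon\sum_{i\in P}a_i^-$, and hence
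$$\Big\langle\Psi,\sum_{i\in G\cup G'}\psi_i\Big\rangle\le\sum_{i\in G}a_i^++\sum_{i\in G'}a_i\le0.$$
We output $G$ and add $G\cup G'$ to $R$. We have $|G\cup G'|\le d+2+216\epsilon n\le h$. So $|R|$ grows by at most $h$ and $\|\Psi\|^2$ grows by at most $5h^2\epsilon^2$, as required. In each step the $z_i$ and $a_i$ are computed afresh from the $u_i$, so their bit length stays polynomial.
\end{proof}

\begin{lemma}\label{lem:prefix}
Suppose that $u_1,\dots,u_n\in\R^d$ satisfy \eqref{eq:centered}. Then in deterministic polynomial time we can find $G\subseteq[n]$ with $|G|\le d+1$ and $0\in\conv\{u_i:i\in G\}$, such that
$$|G\cap[m]|\le72\epsilon m\qquad\text{for every }m.$$
\end{lemma}

\begin{proof}
If $\epsilon\ge1/72$ then the last condition is vacuous, and Carath\'eodory's theorem suffices. So assume $\epsilon<1/72$. Let $L=1/\epsilon$ and $m^*=\lfloor d/(18\epsilon)\rfloor$, so that $18m^*\le n$.

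We maintain weights $w\ge0$ with $\sum_iw_iu_i=0$, starting from $w_i=1$ for all $i$. There are rounds $m=1,\dots,m^*$. In round $m$, the weights with $i\le m$ are confined to $[0,L]$ and the others to $[0,2]$. Call an index {\em free} if its weight is in the interior of its interval. We use the potential
$$Q_m(w)=4\epsilon\sum_{i\le m}w_i(2L-w_i)+\sum_{i>m}(w_i-1)^2,$$
all of whose terms are nonnegative. A {\em move} is a nonzero vector $\delta$, supported on the free indices, with
$$\sum_i\delta_iu_i=0\qquad\text{and}\qquad\sum_{i>m}\delta_i^2\le4\epsilon\sum_{i\le m}\delta_i^2.$$
The inequality says that $Q_m$ is concave along the line through $w$ in direction $\delta$. The weights allowed on this line form a segment, and $Q_m$ is no larger than $Q_m(w)$ at one of its two endpoints. We go to that endpoint, where one more index has stopped being free. The round ends when there is no move, which happens after at most $n$ moves. Note that a weight that reaches zero stays zero in all later rounds.

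Initially $Q_0=0$. At the start of round $m$ we have $w_m\le2$, and so $Q_m(w)\le Q_{m-1}(w)+16$. Hence $Q_m(w)\le16m$ at the end of round $m$. Each $i\le m$ with $w_i=L$ contributes $4/\epsilon$ to the potential, so there are at most $4\epsilon m$ of them. Each $i>m$ that is not free contributes $1$, so there are at most $16m$ of them. By Claim~\ref{claim:free} below, at most $68\epsilon m$ indices $i\le m$ are free. Thus from the end of round $m$ onward, at most $72\epsilon m$ indices in $[m]$ have positive weight.

After the last round, all but at most $17m^*<n$ indices are free, so $w\ne0$. By Carath\'eodory's theorem, which is algorithmic, we can find a subset $G$ of the support of $w$ with $|G|\le d+1$ and $0\in\conv\{u_i:i\in G\}$. We have proved the bound on $|G\cap[m]|$ for $m\le m^*$. For $m>m^*$ it holds because $|G|\le2d<36\epsilon m$.

It remains to bound the running time. Finding a move amounts to testing whether a rational quadratic form is positive definite on a rational subspace, and producing a witness if it is not. Gaussian elimination does this. The resulting $\delta$ depends on $w$ only through the set of free indices, so it has polynomial bit length. Each move therefore applies an affine map of polynomial bit length to $w$, and there are at most $n^2$ moves.
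\end{proof}

\begin{claim}\label{claim:free}
At the end of round $m$ in the proof of Lemma~\ref{lem:prefix}, at most $68\epsilon m$ indices $i\le m$ are free.
\end{claim}

\begin{proof}
Let $F$ be the set of free indices that are at most $m$, and let $A$ be the set of all other free indices. At most $17m$ indices lie outside $A$. So if $M_A=\sum_{i\in A}u_iu_i^T$, then $I-M_A$ is positive semidefinite with trace at most $17\epsilon m$. Let $E$ be the span of the eigenvectors of $M_A$ with eigenvalue at least $1/2$. It has codimension at most $34\epsilon m$. Given $y\in E$, the coefficients $\delta_i=-\ip{M_A^+y}{u_i}$, where $M_A^+$ is the pseudoinverse, satisfy
\begin{equation}\label{eq:absorb}
\sum_{i\in A}\delta_iu_i=-y\qquad\text{and}\qquad\sum_{i\in A}\delta_i^2=y^TM_A^+y\le2\|y\|^2.
\end{equation}

The Gram matrix of $\{u_i:i\in F\}$ has trace at most $\epsilon|F|$, so at least half of its eigenvalues are at most $2\epsilon$. Hence there is a subspace of $\R^F$ of dimension at least $|F|/2$ on which
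$$\Big\|\sum_{i\in F}\delta_iu_i\Big\|^2\le2\epsilon\sum_{i\in F}\delta_i^2.$$
If $|F|>68\epsilon m$, this subspace contains a nonzero $\delta$ for which $y=\sum_{i\in F}\delta_iu_i$ lies in $E$. Extending $\delta$ to $A$ by \eqref{eq:absorb} gives a move, which contradicts the fact that the round has ended.
\end{proof}

\section{An Algorithm for Radial Isotropic Position}\label{sec:alg}

The one step we have not yet implemented is Theorem~\ref{thm:scale}. For lists with one element, algorithms for radial isotropic position are known \cite{HM, DTK}. Since we only need a constant factor approximation, we can repeatedly stretch a direction that has too little mass. Such stretching steps also appear in \cite{F, DTK}.

\begin{proof}[Proof of Theorem~\ref{thm:scale}]
We maintain a rational matrix $T$ with positive determinant, starting from $T=I$. In each iteration we compute rational numbers $t(x)$ with $\|Tx\|\le t(x)\le1.01\|Tx\|$, and define $u(x)$, $p(x)$ and $M$ as in the statement. Since $\|Tu(x)\|\le1$, the matrix $S=TMT^T$ has trace at most $N$. If $S\succeq\frac N{5d}I$ then we stop, because
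$$u(x)^TM^{-1}u(x)=(Tu(x))^TS^{-1}(Tu(x))\le5d/N.$$

Otherwise we can find a direction in which the quadratic form of $S$ is less than $N/(5d)$. Round it to an integer vector $\theta$ with entries of $O(\log(2d))$ bits, so that the unit vector $\hat\theta=\theta/\|\theta\|$ moves by at most $1/(100d)$. Then $\hat\theta^TS\hat\theta\le0.22N/d$. We replace $T$ by the rational matrix $T'=(I+\hat\theta\hat\theta^T)T$.

To bound the number of iterations, let $h_j(T)=\sum_{x\in X_j}\|Tx\|$ and
$$\Phi(T)=\sum_{j=1}^N\ln h_j(T)-\frac Nd\ln\det T.$$
We claim that $\Phi\ge0$. Given any $d$ of the lists, pick a basis with one vector from each. Its determinant is a nonzero integer. By Hadamard's inequality, the product of the corresponding $d$ numbers $h_j(T)$ is at least $\det T$. Taking logarithms and averaging over all choices of $d$ lists proves the claim.

Next we show that $\Phi$ decreases. We have
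$$\|T'x\|=\sqrt{\|Tx\|^2+3\ip{\hat\theta}{Tx}^2}\le\|Tx\|+\frac{3\ip{\hat\theta}{Tx}^2}{2\|Tx\|},$$
and therefore
$$\sum_{j=1}^N\ln\frac{h_j(T')}{h_j(T)}\le\frac32\sum_{j=1}^N\sum_{x\in X_j}\frac{\ip{\hat\theta}{Tx}^2}{h_j(T)\,\|Tx\|}\le\frac32\,(1.01)^2\,\hat\theta^TS\hat\theta\le\frac{3N}{8d}.$$
Meanwhile the determinant doubles, so $\Phi$ drops by at least $(\ln2-3/8)N/d\ge0.3N/d$. Since $\Phi(I)$ is polynomial in the input size, so is the number of iterations. Finally, $T$ is a product of polynomially many rational matrices of polynomial bit length, so its own bit length stays polynomial.
\end{proof}

The number of iterations depends on the bit length of the input, as do the perturbations. We leave open whether Theorems~\ref{thm:color} and~\ref{thm:tv} have strongly polynomial versions.

\end{document}
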